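\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def\qed{\hfill \rule{4pt}{7pt}}
\def\pf{\noindent {\it Proof. }}

\begin{document}

\title{The Kelmans-Seymour theorem without connectivity:\\ planar ends and forbidden branch vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph on at least two vertices in which every vertex, except possibly $x$, has degree at least 5. We show that $G$ contains a $TK_5$ in which $x$ is not a branch vertex, or at most three vertices cut off a planar part of $G$ that avoids $x$. No connectivity is assumed. It follows that every graph of minimum degree at least 5 contains $TK_5$ or $K_4^-$, which answers a question of Mader, and that graphs with no $TK_5$ are 5-choosable. For quasi-4-connected nonplanar graphs, we show that the branch vertices can be kept out of any connected set whose contraction leaves all other vertices with degree at least 5.
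\end{abstract}

\section{Introduction}

We write $TK$ for a subdivision of a graph $K$, and call the vertices that come from $K$ its {\it branch vertices}. The graph $K_4^-$ is $K_4$ minus an edge. The conjecture of Kelmans and Seymour states that every 5-connected nonplanar graph contains $TK_5$. Ma and Yu \cite{MY10,MY13} proved it in the presence of $K_4^-$, and He, Wang and Yu \cite{HWYI,HWYII,HWYIII,HWYIV} proved it in general.

The general proof contracts a connected subgraph to one vertex, so it needs control over how a $TK_5$ uses that vertex. The main theorem of \cite{HWYIII} provides such control for a vertex $x_1$ that has degree 3 in an induced $K_4^-$ of a 5-connected nonplanar graph $G$. It has three alternatives:
\begin{itemize}
\item [(a)] Some $TK_5$ in $G$ does not have $x_1$ as a branch vertex.
\item [(b)] Some $K_4^-$ in $G$ avoids $x_1$ or has $x_1$ as a vertex of degree 2.
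\item [(c)] For a suitable choice of the $K_4^-$, a $TK_5$ remains whenever we keep at $x_1$ only its three edges in the $K_4^-$ and two others.
\end{itemize}
A similar theorem for a vertex of degree 2 in $K_4^-$ is proved in \cite{HWYII}.

We remove the $K_4^-$, the alternatives (b) and (c), and the connectivity hypothesis. A {\it planar end} of a graph $G$ is a nonempty set $A\subseteq V(G)$ whose set $N(A)$ of outside neighbors has size at most 3, such that $G[A\cup N(A)]$ has a plane drawing with $N(A)$ on one face.

\begin{theo}\label{main}
Let $G$ be a graph with $|V(G)|\ge 2$, let $x\in V(G)$, and suppose every vertex other than $x$ has degree at least $5$. Then one of the following holds:
\begin{itemize}
\item [$(i)$] $G$ contains a $TK_5$ in which $x$ is not a branch vertex.
\item [$(ii)$] $G$ has a planar end not containing $x$.
\end{itemize}
\end{theo}

A 4-connected graph with a planar end is planar. So in the setting of \cite{HWYIII}, alternative (a) always holds. Because Theorem~\ref{main} applies to graphs of any connectivity, it also has the following consequences. The first answers a question of Mader \cite{Ma98}.

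\begin{coro}\label{mader}
Every graph of minimum degree at least $5$ contains $TK_5$ or $K_4^-$.
\end{coro}

\begin{coro}\label{choose}
Every graph containing no $TK_5$ is $5$-choosable.
\end{coro}

Corollary~\ref{choose} extends the theorems of Thomassen \cite{Th94} for planar graphs and \v{S}krekovski \cite{Sk98} for graphs with no $K_5$-minor. The edge bound in \cite{Ma98} gives 6 in place of 5, and 5 is best possible by \cite{Vo93}.

Our second theorem replaces $x$ by a set of any size, on which no degree condition is imposed. A graph is {\it quasi-4-connected} if it is 3-connected and has no 3-separation with at least two vertices on each side outside the cut. A set of vertices is {\it connected} if it is nonempty and induces a connected subgraph.

\begin{theo}\label{set}
Let $G$ be a quasi-$4$-connected nonplanar graph and let $F\subsetneq V(G)$ be connected. Suppose every vertex outside $F$ has degree at least $5$ in $G$ and at least $4$ in $G-F$. Then $G$ contains a $TK_5$ with no branch vertex in $F$.
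\end{theo}

The graph $K_{4,4}$ shows that degree 4 is not enough in Theorem~\ref{main}. In Theorem~\ref{set}, degree 3 in $G-F$ is not enough, even for 5-connected graphs. To see this, join both ends of an edge to all vertices of a 3-connected cubic graph, and let $F$ consist of these two ends. Five branch vertices outside $F$ would need five edges to $F$, and a $TK_5$ with no branch vertex in $F$ has at most four. Our results do not settle Haj\'os' conjecture that graphs with no $TK_5$ are 4-colorable, since a minimal counterexample may have vertices of degree 4.

The proofs do not use the Kelmans-Seymour theorem or the results of \cite{MY10,MY13,HWYI,HWYII,HWYIII}, but several ideas come from earlier work. Forbidding a vertex to be a branch vertex goes back to Thomassen \cite{Th74,Th96}, who studied it under conditions on the number of edges. Our way of growing a connected set is modeled on the maximum adjacency orderings of Mader \cite{Ma73} and of Nagamochi and Ibaraki \cite{NI92}. Lemma~\ref{kur} is close to known results on rooted $K_4$-minors, see \cite{FW13}. Completing a wheel in a planar part to a $TK_5$ is a method of \cite{MY10}, and discharging is used for this problem in \cite{AK10,KMY15,HWYI}.

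Section 2 fixes notation and quotes two known results. In Section 3 we grow a connected set while keeping fans from it to the vertices of small degree in its complement. In Section 4 we show that this process gives a $TK_5$ or a planar part with few vertices of small degree. Section 5 finds a $TK_5$ from such a planar part, and Section 6 completes the proofs.

\section{Lemmas}

Graphs are finite and simple. For $X\subseteq V(G)$, let $\partial X$ be the set of vertices of $X$ with a neighbor outside $X$. A {\it fan} from a vertex $w$ to a set $T$ not containing $w$ consists of paths from $w$ to the vertices of $T$, one for each, pairwise disjoint except for $w$. For $Z\subseteq V(H)$, we say that $(H,Z)$ is {\it planar} if $H$ has a plane drawing with $Z$ on one face.

The {\it segments} of a subdivision are the paths that replace the original edges. We use three standard facts about a planar subdivision of a 3-connected graph. Its facial cycles do not depend on the drawing. Two facial cycles meet in at most a vertex or a segment. A facial cycle containing two vertices of a segment contains that segment.

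Let $v_1,\ldots,v_n$ be distinct vertices. A {\it cross} on $v_1,\ldots,v_n$ is a pair of disjoint paths, one from $v_i$ to $v_k$ and one from $v_j$ to $v_l$ with $i<j<k<l$, that have no internal vertex in $\{v_1,\ldots,v_n\}$. A cross on a cycle is a cross on its vertices in cyclic order. We need the two paths theorem of Seymour \cite{Se80} in the following form, see \cite[(2.4)]{RS90}.

\begin{lem}\label{2path}
Let $G$ be a graph and let $v_1,\ldots,v_n\in V(G)$ be distinct, $n\ge 4$. Then one of the following holds:
\begin{itemize}
\item [$(i)$] $G$ has a cross on $v_1,\ldots,v_n$.
\item [$(ii)$] There is a collection ${\cal Q}$ of disjoint subsets of $V(G)-\{v_1,\ldots,v_n\}$, with no edge between two of them, such that $|Q|\ge 2$ and $|N(Q)|\le 3$ for all $Q\in {\cal Q}$, and the graph obtained by identifying each $Q\in{\cal Q}$ to a single vertex can be drawn in a closed disc with $v_1,\ldots,v_n$ on the boundary in this order.
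\end{itemize}
\end{lem}

The next result, due to Thomassen \cite{Th94}, is needed only for Corollary~\ref{choose}.

\begin{lem}\label{list}
Let $G$ be a plane graph and $u$ a vertex on its outer face. Suppose $u$ has a nonempty list, the other vertices on the outer face have lists of size at least $3$, and all remaining vertices have lists of size at least $5$. Then $G$ can be colored from these lists.
\end{lem}

A {\it region} of $G$ is a nonempty set $X\subsetneq V(G)$ such that $G-X$ is connected and every vertex of $X-\partial X$ has degree at least 5. Let $G_X$ be obtained from $G$ by contracting $G-X$ to a vertex $m$. For $Y\subseteq V(G)$ put
$$\lambda(Y)=\sum_{v\in Y}\max\{0,\,4-d_{G[Y]}(v)\}.$$
A {\it cap} is a region $X$ such that $|X|\ge 2$, $\lambda(X)\le 5$, and $G_X$ is planar.

Let $X$ be a region and $\emptyset\ne Y\subseteq X$. We denote by $R_Y$ the vertex set of the component of $G-Y$ containing $G-X$, and put $\widehat Y=V(G)-R_Y$. We denote by $Y^+$ the union of $Y$ and the set of vertices of $X$ with at least two neighbors in $Y$.

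\begin{lem}\label{sub}
Let $X$ be a region and $\emptyset\ne Y\subseteq X$.
\begin{itemize}
\item [$(i)$] $\widehat Y$ is a region, $Y\subseteq \widehat Y\subseteq X$, and $\lambda(\widehat Y)\le\lambda(Y)$. The set $\widehat Y$ avoids every component of $G[X]-Y$ that meets $\partial X$. If $G_X$ is planar then so is $G_{\widehat Y}$.
\item [$(ii)$] Suppose the vertices of $Y$ contribute $c$ to $\lambda(X)$. Let $k=|Y^+-Y|$, and let $l$ be the number of vertices of $X-Y$ with exactly one neighbor in $Y$. Then $\lambda(Y^+)\le c+2k+l$.
\end{itemize}
\end{lem}

\pf We have $\widehat Y-Y\subseteq \widehat Y-\partial\widehat Y\subseteq X-\partial X$, and $G_{\widehat Y}$ is a contraction of $G_X$. This gives $(i)$. For $(ii)$, each vertex of $Y^+-Y$ has degree at least 2 in $G[Y^+]$, and the vertices of $Y$ lose $l$ edges in total when we pass from $X$ to $Y^+$. \qed

\section{Fans}

In this section $G$ is a connected graph and $F\subseteq V(G)$ is a fixed set such that $V(G)-F$ is a region. Let $M$ be connected with $F\subseteq M\subsetneq V(G)$. Then $V(G)-M$ is also a region. A vertex is {\it low for $M$} if it has degree at most 3 in $G-M$. We call $M$ {\it rich} if the following two conditions hold.
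\begin{itemize}
\item [(R1)] For any distinct $t_1,t_2,t_3\in N(M)$ with $t_1,t_2$ low, and any $c\in M$, some component of $G[M]-c$ is adjacent to $t_1$ and to one of $t_2,t_3$.
\item [(R2)] For any four vertices of $N(M)$, at least three of which are low, there is a fan to them from a vertex of $M-F$ with all internal vertices in $M$.
\end{itemize}
Note that $M$ is rich if at most one vertex is low for $M$. By Menger's theorem and the connectedness of $M$, (R1) gives a fan from $t_1$ to $\{t_2,t_3\}$ with all internal vertices in $M$.

The center of the fan in (R2) may depend on the four vertices. This freedom allows us to enlarge $M$ without any assumption on connectivity.

\begin{lem}\label{grow}
Let $M$ be rich and $v\in N(M)$, with $M':=M\cup\{v\}\ne V(G)$. Suppose that $v$ is low for $M$, or that no vertex is low for $M$. Then $M'$ is rich.
\end{lem}

\pf A vertex that is low for $M'$ has degree at most 4 in $G-M$, and so belongs to $N(M)$. A vertex of $N(M')$ not adjacent to $v$ also belongs to $N(M)$. Moreover,
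\begin{itemize}
\item [(1)] if $t$ is low for $M'$ and $tv\notin E(G)$, then both $t$ and $v$ are low for $M$.
\end{itemize}

To prove (R1) for $M'$, let $t_1,t_2,t_3,c$ be given. If $c=v$ then $G[M]$ is the required component. So let $c\in M$. First suppose $t_1v\in E(G)$. If $v$ is adjacent to $t_2$ or $t_3$, take the component of $G[M']-c$ containing $v$. Otherwise the same component works, by (1) and (R1) for $M$ and $v,t_2,t_3$.

Now suppose $t_1v\notin E(G)$. If $v$ is adjacent to neither $t_2$ nor $t_3$, apply (R1) for $M$ to $t_1,t_2,t_3$. Otherwise apply it to $t_1,v,t_2$. This gives a component of $G[M]-c$ adjacent to $t_1$ and to $v$ or $t_2$, and the component of $G[M']-c$ containing it is as required.

To prove (R2), let $T$ be the given set of four vertices, and let $j$ be the number of neighbors of $v$ in $T$. If $j\ge 3$ then $v$ is the center of a fan to $T$, with at most one path through $M$. If $j=2$, let $t,t'\in T$ be the vertices not adjacent to $v$, with $t$ low. By (1) and (R1), there is a fan from $v$ to $\{t,t'\}$ through $M$; we add the two edges from $v$ to $T$. If $j=1$, let $t\in T$ be adjacent to $v$. By (1), we can apply (R2) for $M$ to $(T-\{t\})\cup\{v\}$; we then add the edge $vt$. If $j=0$, we apply (R2) for $M$ to $T$. \qed

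\section{Substructure}

To use (R2) we need a $TK_4$ in $G-M$ with three low branch vertices. We obtain it by enlarging $M$ as long as $G-M$ contains the following structure.

Let $X$ be a region. A {\it twist} in $X$ is a subgraph $K$ of $G[X]$ such that $K$ is a subdivision of a 3-connected graph and $(K,N(R_K))$ is not planar, where $R_K:=R_{V(K)}$. If $X'\subseteq X$ is a region containing $V(K)$, then $K$ is a twist in $X'$ if and only if it is a twist in $X$.

\begin{lem}\label{kur}
Let $X$ be a region with no twist, and let $T$ be a $TK_5$ or a $TK_{3,3}$ in $G_X$. Then $T$ is a $TK_{3,3}$ and $m$ is a branch vertex of $T$. Moreover, if $a,b$ are the other branch vertices on the same side as $m$, then the three components of $T-\{m,a,b\}$ lie in different components of $G[X]-\{a,b\}$.
\end{lem}

\pf If $m\notin V(T)$ then $T$ is a twist. So $m\in V(T)$. If $T$ is a $TK_5$, choose a branch vertex that equals $m$ or is an end of a segment with $m$ in its interior. Deleting this vertex and the interiors of its four segments leaves a twist. If $T$ is a $TK_{3,3}$ and $m$ is interior to a segment, deleting that interior leaves a twist. This proves the first assertion.

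Thus $T$ contains three independent paths $P_1,P_2,P_3$ from $a$ to $b$ that avoid $m$. Let $T_i$ be the component of $T-\{m,a,b\}$ containing the interior of $P_i$. If the second assertion fails, we may assume that $G[X]-\{a,b\}$ has a path from $T_1$ to $T_2$ internally disjoint from $T$. Extend it inside $T_1\cup T_2$ to a path $P$ from $P_1$ to $P_2$ that meets $P_1\cup P_2$ only in its ends. Then $K:=P\cup P_1\cup P_2\cup P_3$ is a $TK_4$. Following the three segments of $T$ from $m$, we see that $N(R_K)$ meets $T_1$, $T_2$ and the interior of $P_3$. The only facial cycles of $K$ containing $P_3$ are $P_1\cup P_3$, which avoids $T_2$, and $P_2\cup P_3$, which avoids $T_1$. So $K$ is a twist, a contradiction. \qed

\begin{lem}\label{six}
Let $X$ be a region containing no twist and no cap. Then $\lambda(Y)\ge 6$ for all $Y\subseteq X$ with $|Y|\ge 2$.
\end{lem}

\pf Suppose not. By Lemma~\ref{sub}$(i)$, there is a region $Y\subseteq X$ with $|Y|\ge 2$ and $\lambda(Y)\le 5$. Choose a minimal one. Since $Y$ is not a cap, $G_Y$ is not planar. By Kuratowski's theorem and Lemma~\ref{kur}, there are $a,b\in Y$ such that three components of $G[Y]-\{a,b\}$ meet $\partial Y$. One of them, with vertex set $Q$, contributes at most 1 to $\lambda(Y)$; so $|Q|\ge 2$. Apply Lemma~\ref{sub} in the region $Y$. We get $\lambda(Q^+)\le 5$, and $\widehat{Q^+}$ contradicts the choice of $Y$. \qed

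\begin{lem}\label{K4}
Let $X$ be a region containing a twist but no cap, let $H=G[X]$, and let $L$ be the set of vertices of degree at most $3$ in $H$. Suppose $L\ne\emptyset$ and every twist in $X$ contains $L$. Then $H$ contains a $TK_4$ with three branch vertices in $L$ and the fourth in $\partial X$.
\end{lem}

\pf Note that $L\subseteq\partial X$ and that $H$ has minimum degree at least 2. For $z\in L$, the set $X-\{z\}$ is a region with no twist. So by Lemma~\ref{six},
\begin{itemize}
\item [(1)] $\lambda(Y)\ge 6$ whenever $Y\subseteq X$, $|Y|\ge 2$ and $L\not\subseteq Y$.
\end{itemize}
If $z\in L$ has degree $d$ in $H$, then $6\le\lambda(X-\{z\})\le\lambda(X)-(4-d)+d$. Hence $\lambda(X)\ge 10-2d$. It follows that $|L|\ge 3$, and that $|L|\ge 4$ if $H$ has no vertex of degree 2.

\begin{itemize}
\item [(2)] If $\emptyset\ne Q\subseteq X-L$ and $|N_H(Q)|\le 3$, then $|N_H(Q)|=3$ and each vertex of $N_H(Q)$ has at least two neighbors in $Q$.
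\end{itemize}
Indeed, $|Q|\ge 2$, because the vertices of $Q$ have degree at least 4 in $H$. If (2) fails then $|Q^+-Q|\le 2$, so $L\not\subseteq Q^+$. Also $\lambda(Q^+)\le 5$ by Lemma~\ref{sub}$(ii)$. This contradicts (1).

\begin{itemize}
\item [(3)] $H$ is a subdivision of a 3-connected graph.
\end{itemize}
Let $K$ be a twist. Since $L\subseteq V(K)$, (2) implies that $H$ is 2-connected. It suffices to show that in every 2-separation of $H$ with a vertex outside the cut on each side, one side is a path. One side, say $H_2$, contains at most a path of $K$, and by (2) it does contain a path of $K$ joining the two vertices of the cut.

Suppose $H_2$ is not a path. Then it has a 2-connected block $B$, attached to the rest of $H$ at two vertices $a,b$. Here $P:=K\cap B$ is an $a$-$b$ path inside a segment of $K$. By (2), $B-\{a,b\}$ contains some $z\in L$, and $z$ lies on $P$. Let $P'$ be an $a$-$b$ path in $B-z$, and obtain $K'$ from $K$ by replacing $P$ with $P'$. As $z\notin V(K')$, the graph $K'$ is not a twist. So $K'$ is planar and $N(R_{K'})$ lies on a facial cycle.

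We have $z\in R_{K'}$. Following $P$ from $z$ in both directions gives two vertices of $P'$ in $N(R_{K'})$, so this facial cycle contains $P'$. A path from $G-X$ to a vertex of $K-P$ that is internally disjoint from $K$ can be shortened to avoid $B$. Hence $N(R_K)-V(P)\subseteq N(R_{K'})$. Therefore $(K,N(R_K))$ is planar, a contradiction. This proves (3).

\medskip
For $z\in L$, we regard $H$ as a subgraph of $G_{X-\{z\}}$, with $z$ in the role of $m$. We may assume that
\begin{itemize}
\item [(4)] $H$ is planar.
\end{itemize}
For otherwise, let $T$ be a $TK_5$ or $TK_{3,3}$ in $H$. By Lemma~\ref{kur}, $T$ is a $TK_{3,3}$ and every $z\in L$ is a branch vertex of $T$. In particular $|L|\ge 4$. If each side of $T$ has two vertices of $L$, these four are the branch vertices of a $TK_4$ in $T$, and we are done. So suppose one side $\{z,a,b\}$ is contained in $L$ and the other has just one vertex of $L$. By Lemma~\ref{kur}, $H-\{z,a,b\}$ has three components, each joined to each of $z,a,b$ by exactly one edge. One of them avoids $L$, contrary to (2).

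\medskip
Fix a plane drawing of $H$. We may also assume that
\begin{itemize}
\item [(5)] any $z\in L$ and $y\in\partial X$ lie on a common face of $H$.
\end{itemize}
Suppose not. Then $H+zy$ is a nonplanar subgraph of $G_{X-\{z\}}$. By Lemma~\ref{kur}, there are vertices $a,b$ and components $D_1,D_2,D_3$ of $H-\{z,a,b\}$, each adjacent in $H+zy$ to all of $z,a,b$. By (4), one of them, say $D_3$, is not adjacent to $z$ in $H$. So $y\in V(D_3)$, and by (3), $D_3$ is the interior of a segment of $H$ with ends $a,b$.

Thus $y\in L$, and the same argument applies with $y$ and $z$ exchanged. So $z$ is interior to a segment, with ends $u,v$ say. Each of $D_1,D_2$ contains a neighbor of $z$ and is adjacent to both $a$ and $b$, so it contains the corresponding end of this segment. Hence $u,v$ lie in different components of $H-\{z,a,b\}$. By symmetry, $a,b$ lie in different components of $H-\{y,u,v\}$. It follows that every component of $H-\{a,b,u,v\}$ has at most two neighbors in $H$. By (3), $H$ is a $TK_4$, and the lemma holds.

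\medskip
The set $L$ is not contained in one segment of $H$. For otherwise, as $|L|\ge 3$, deleting the interior of that segment would leave a set $Y$ with $L\not\subseteq Y$ and $\lambda(Y)\le 4$. So at most one facial cycle contains $L$. If none does, let $Z=L$. If one does, then it misses some $y\in\partial X$, since $X$ contains a twist; let $Z=L\cup\{y\}$. In both cases,
\begin{itemize}
\item [(6)] any two vertices of $Z$ lie on a common face of $H$, but no face is incident with all of $Z$.
\end{itemize}
It suffices to find a $TK_4$ in $H$ with all branch vertices in $Z$. By (3), we may assume $Z\ne X$. For the vertex set $Q$ of a component of $H-Z$, let $J_Q$ be the subgraph formed by the edges of $H$ with an end in $Q$.

\begin{itemize}
\item [(7)] $|N_H(Q)|=3$, and some face of $J_Q$ is bounded by a cycle $C_Q$ containing $N_H(Q)$.
\end{itemize}
Suppose $Q$ has four neighbors in $H$. Take a tree with these as its leaves and all other vertices in $Q$, and label them $z_1,z_2,z_3,z_4$ in their cyclic order around the tree. Let $f$ be a face incident with $z_1$ and $z_3$. An arc through $f$ and a path in the tree form a closed curve separating $z_2$ from $z_4$. So by (6), $z_2$ and $z_4$ lie on $f$ as well. Join a point of $f$ to $z_1,\ldots,z_4$ by arcs in $f$. These arcs and the tree divide the sphere into four parts, each with only two of the $z_i$ on its boundary. Any other vertex of $Z$ lies inside one of the parts, and can share with the remaining $z_i$ no face but $f$. So all of $Z$ lies on $f$, contrary to (6).

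Hence by (2), $N_H(Q)=\{a_1,a_2,a_3\}$ and each $a_i$ has two neighbors in $Q$. The graph $J_Q$ is 2-connected. For a cut vertex $c$ would lie in $Q$, some component of $J_Q-c$ would contain at most one $a_i$, and the vertices of $Q$ in that component would contradict (2). Any two of the $a_i$ share a face of $J_Q$. If no face of $J_Q$ is incident with all three, we get a closed curve through $a_1,a_2,a_3$ and three distinct faces. It avoids $Q$ and has an edge at $a_1$ on each side, which is impossible as $Q$ is connected. This proves (7).

\medskip
Fix $Q$, with $N_H(Q)=\{a_1,a_2,a_3\}$. Suppose no component of $H-V(J_Q)$ is adjacent to all $a_i$. Then by (3), $H$ is the union of $J_Q$ and independent paths joining distinct pairs from $\{a_1,a_2,a_3\}$. These paths can be drawn along $C_Q$, in the face that it bounds, so that all their vertices and $a_1,a_2,a_3$ lie on one face. This contradicts (6).

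So some component $W$ of $H-V(J_Q)$ is adjacent to all $a_i$. For every component $Q'$ of $H-Z$ inside $W$, replace $J_{Q'}$ by $C_{Q'}$. A common neighbor of $Q$ and $Q'$ has degree at least 4 in $H$, so there is at most one. Therefore what remains of $W$ is still connected and adjacent to all $a_i$. It thus contains the center $w$ of a fan to $\{a_1,a_2,a_3\}$. The remaining vertices of each $Q'$ have degree 2, so $w\in Z$. This fan and $C_Q$ form the required $TK_4$. \qed

\medskip
We now combine Lemmas~\ref{grow} and \ref{K4}.

\begin{lem}\label{process}
Let $G$ be a connected graph and $X=V(G)-F$ a region with $|X|\ge 2$ and $\lambda(X)\le 5$. Suppose $F$ is rich. Then one of the following holds:
\begin{itemize}
\item [$(i)$] $G$ contains a $TK_5$ with no branch vertex in $F$.
\item [$(ii)$] $X$ contains a cap.
\end{itemize}
\end{lem}

\pf Suppose $(ii)$ fails. Then $X$ contains a twist, by Lemma~\ref{six}. Let $M$ be a maximal rich set such that $V(G)-M$ contains a twist.

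Some vertex is low for $M$. For otherwise, choose $v\in N(M)$ of minimum degree in $G-M$. Either this degree is 4, or $G-M$ has minimum degree at least 5. In both cases $\lambda(V(G)-M-\{v\})\le 4$. So $M\cup\{v\}$ contradicts the choice of $M$, by Lemmas~\ref{grow} and \ref{six}.

By Lemma~\ref{grow} and the choice of $M$, every twist in $V(G)-M$ contains all low vertices. So by Lemma~\ref{K4}, $G-M$ contains a $TK_4$ whose branch vertices lie in $N(M)$ and include three low vertices. Adding the fan given by (R2), we obtain $(i)$. \qed

\section{Planar regions}

In this section we deal with $(ii)$ of Lemma~\ref{process}.

\begin{lem}\label{cap}
Let $G$ be a quasi-$4$-connected nonplanar graph and $X$ a cap in $G$. Then $G$ contains a $TK_5$ with all branch vertices in $X$.
\end{lem}

\pf Suppose not. We may assume that no proper subset of $X$ is a cap.

\begin{itemize}
\item [(1)] $G[X]$ is 2-connected.
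\end{itemize}
We have $|X|\ge 3$, as $\lambda(X)\le 5$. Suppose $G[X]-c$ is disconnected for some $c\in X$. Each of its components meets $\partial X$. One of them, with vertex set $Q$, contributes at most 2 to $\lambda(X)$; so $|Q|\ge 2$. By Lemma~\ref{sub}, $\widehat{Q^+}$ is a smaller cap. This proves (1).

\medskip
Draw $G_X$ in the plane with $m$ in the outer face of $G[X]$, and let $D$ be the outer cycle of $G[X]$. The vertices of $D$ are {\it outer} and the other vertices of $X$ are {\it inner}. Note that $\partial X\subseteq V(D)$. We first show that certain small cuts do not exist.

\begin{itemize}
\item [(2)] Let $S\subseteq X$. If $|S|\le 5$, then the component of $G-S$ containing $G-X$ misses at most one vertex of $G-S$. If $|S|\le 4$, then $G-S$ is connected.
\end{itemize}
The second statement follows from the first, as a missed vertex has degree at least 5. Suppose the first fails. Choose a maximal connected set $R\supseteq V(G)-X$ such that $S:=N(R)$ has at most five vertices and $U:=V(G)-R-S$ has at least two.

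The edges with an end in $U$ can be drawn with $S$ on one face. Adding a cycle through $S$ and a vertex joined to $S$, we get from Euler's formula that there are at most $3|U|+2$ such edges. The degrees of the vertices of $U$ sum to at least $5|U|$, so $G[U]$ has at least $2|U|-2$ edges. Also $G[U]$ is not $K_4$, since $R\cup S$ would lie in one face of this $K_4$ and the vertex off that face would have degree 3. Hence $|U|\ge 5$.

Each $s\in S$ has at least two neighbors in $U$, or we could add $s$ to $R$. Let $S_2$ be the set of those with exactly two, and $W$ the set of their neighbors in $U$. If $|W|<|S_2|$, then $U-W$ is nonempty and has at most four neighbors; so $|U-W|\ge 2$ and we could add $S_2$ to $R$. Thus $|W|\ge |S_2|$, and $Y:=U\cup(S-S_2)$ satisfies
$$\lambda(Y)\le (|S|-|S_2|)+(2|S_2|-|W|)\le 5.$$
By the minimality of $X$, $\widehat Y=X$, and so $\partial X\subseteq S-S_2$. But then for any $s\in\partial X$ we have $\lambda(X-\{s\})\le 4$, and $X-\{s\}$ is a smaller cap. This proves (2).

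\begin{itemize}
\item [(3)] Let $S\subseteq V(G)$ have at most two vertices that are not inner. If $|S|\le 5$, then some component of $G-S$ misses at most one vertex of $G-S$. If $|S|\le 4$, then $G-S$ is connected.
\end{itemize}
By (2), we may assume $S\not\subseteq X$. Then $|S\cap X|\le 4$ and $D-S$ is connected. A component of $G-S$ avoiding $D$ either lies in $G-X$ and has at most two neighbors, or consists of inner vertices and has all its neighbors in $S\cap X$. Neither is possible, so (3) holds.

\medskip
From now on, a {\it face} is a bounded face of $G[X]$ unless another graph is named. By (2), a simple closed curve in the disc bounded by $D$ encloses no vertex if it meets $G$ only in at most four vertices and edges between them. In particular, facial cycles have no chords. A face $f$ is {\it large} if its length $|f|$ is at least 4. A {\it hub} is an inner vertex of degree 5 incident with exactly one large face.

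Let $I$ consist of one inner vertex, of two adjacent inner vertices, or of four hubs on a face of length 5. Then $I$ and its incident edges and faces form an open disc $\Delta$. Let $C_I$ be the closed walk bounding $\Delta$; we write $C_v$ when $I=\{v\}$.

\begin{itemize}
\item [(4)] $C_I$ is an induced cycle, and $G-I-V(C_I)$ is connected and adjacent to every vertex of $C_I$.
\end{itemize}
Any two positions on $C_I$ can be joined by an arc in $\Delta$ whose interior meets $G$ in at most two vertices. A repeated vertex of $C_I$ would give a closed curve through at most three vertices that encloses a vertex. So $C_I$ is a cycle.

Let $R$ be the component of $G-V(C_I)$ containing $G-X$. Its neighbors divide $C_I$ into subpaths. By the planarity of $G_X$, every chord of $C_I$, and every component of $G-I-V(C_I)$ other than $R$, is attached within one such subpath. Consider a subpath with ends $u,u'$. Its internal vertices and the components attached within it are separated from $R$ by $u$, $u'$ and at most two vertices of $I$. By (2) there are no such vertices or components, and (4) follows.

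\begin{itemize}
\item [(5)] $G-I$ has a cross on $C_I$. Given such a cross and a vertex $r$ of $C_I$ that is not one of its ends, there is a cross whose ends are $r$ and three of the given ends.
\end{itemize}
Apply Lemma~\ref{2path} to $G-I$ and $C_I$. If $(ii)$ holds, then ${\cal Q}=\emptyset$ because $G$ is quasi-4-connected, and so $G$ is planar. Hence there is a cross $P,P'$. By (4), there is a path in $G-I$ from $r$ to an internal vertex of one of these paths, say $P$, internally disjoint from $C_I\cup P\cup P'$. Continue it along $P$ to the end that is separated from $r$ on $C_I$ by the ends of $P'$. This proves (5).

\medskip
Call a set $T$ of four vertices of $C_I$ {\it good} if $G[I\cup V(C_I)]$ contains a fan from some $w\in I$ to $T$, and a cycle that encloses $w$ and meets each path of the fan in exactly one vertex. This fan and cycle, together with a cross in $G-I$ whose set of ends is $T$, would form a $TK_5$ with all branch vertices in $X$. So the set of ends of a cross on $C_I$ is never good. In particular, by (5),
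\begin{itemize}
\item [(6)] every inner vertex is incident with a large face.
\end{itemize}

\begin{itemize}
\item [(7)] No face of length 5 has four hubs.
\end{itemize}
Suppose $p_1p_2p_3p_4p_5$ is a face and $I=\{p_1,p_2,p_3,p_4\}$ consists of hubs. We may write
$$C:=C_I=p_5q_0r_1q_1r_2q_2r_3q_3r_4q_4p_5,$$
where the neighbors of $p_i$ off this face are $q_{i-1},r_i,q_i$ for $1\le i\le 4$. By (5), it suffices to show that every set $T$ of four vertices of $C$ with $r_2\in T$ is good. Let $T'=T-\{r_2\}$, $\Lambda=\{p_5,q_0,r_1\}$ and $\Gamma=\{r_3,q_3,r_4,q_4\}$. Whenever we use the cycle $C$ below, the fan has all its internal vertices in $I$.

If $|T\cap\Lambda|\le 1$ and $|T\cap\Gamma|\le 1$, use $w=p_2$ and $C$. If $T'\subseteq N(p_i)$ for some $i\in\{1,4\}$, use $w=p_i$ and $C$. Assume that neither case occurs.

Suppose $|T\cap\Lambda|\ge 2$. Then $T'$ consists of two vertices of $\Lambda$ and a vertex $t\in\Gamma\cup\{q_2\}$. Use $w=p_1$ and $C_{p_1}$. The fan consists of two edges, the path $p_1q_1r_2$, and the path $p_1p_2q_2$ continued along $q_2r_3q_3r_4q_4$ to $t$.

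So let $|T\cap\Gamma|\ge 2$. Write $T'=\{s,t,t'\}$, where $t,t'$ are, in this order, the last two vertices of $T$ on the path $r_3q_3r_4q_4$. As $T'\not\subseteq N(p_4)$, we have $s\ne q_3$. Suppose $s=p_5$; then $t=r_3$. If $t'=q_3$, use $w=p_3$ and $C$. Otherwise use $w=p_4$, the cycle $C_{p_4}$, and the paths $p_4p_5$, $p_4t'$, $p_4q_3r_3$, $p_4p_3q_2r_2$.

Finally, let $s\ne p_5$. We use $w=p_3$ and $C_{p_3}$. The path to $t'$ is $p_3t'$ if $t'=q_3$, and $p_3p_4t'$ otherwise. The path to $t$ is $p_3q_3t$ if $t=r_4$, and $p_3t$ otherwise. If $s\in\{q_2,r_3\}$, the other two paths are $p_3s$ and $p_3p_2r_2$. If $s\in\{q_1,r_1,q_0\}$, they are $p_3q_2r_2$ and the path $p_3p_2q_1$ continued along $q_1r_1q_0$ to $s$. This proves (7).

\medskip
We turn to faces of length 4. Such a face is {\it tight} if it has a hub whose opposite vertex is inner. For an inner vertex $v$, let $\epsilon(v)=\sum(|f|-3)$, where the sum is over the faces $f$ at $v$. A face at $v$ is {\it open for $v$} if it has an outer vertex not adjacent to $v$.

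\begin{itemize}
\item [(8)] Let $hpzp'$ be a face, where $h$ is a hub and $z$ is inner. Then
\begin{itemize}
\item [(8.1)] $z$ is not a hub, and
\item [(8.2)] if $p$ is inner and $\epsilon(p)\le 3$, then some other face is open for $p$, or the other face on the edge $pz$ is open for $z$.
\end{itemize}
\end{itemize}
The neighbors of $h$ form a path $v_1v_2v_3v_4v_5$ with $v_1=p$ and $v_5=p'$. Let $C=C_z$ and $R=G-z-V(C)$. By (4), $R$ is connected and contains $v_2,v_3,v_4$. Any four of the $v_i$ form a good set on $C_h$, so $G-\{h,z\}$ has no cross on $v_1,\ldots,v_5$. Let ${\cal Q}$ be the collection given by Lemma~\ref{2path}$(ii)$.

Let $Q\in{\cal Q}$. Then $h\notin N(Q)$. Since $G$ is quasi-4-connected, $N(Q)$ consists of $z$ and three other vertices. So $Q$ meets the path $C-h$, whose ends are not in $Q$, and hence $Q$ has at least two neighbors on $C$. By (4), and since $v_3\notin Q$, it also has a neighbor in $R$. Thus $N(Q)=\{z,a_1,a_2,a_3\}$ with $a_1,a_3\in V(C)$ and $a_2\in V(R)$, and $Q\cap V(C)$ is the interior of a subpath of $C$ from $a_1$ to $a_3$. By (2), $a_2\notin X$, and by (3), $a_1$ and $a_3$ are outer.

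Obtain $G'$ from $G$ by identifying each $Q\in{\cal Q}$ to a vertex $b_Q$. Then $G'-z$ is planar. The image of $C$ is an induced cycle of $G'-z$. Deleting it leaves a connected graph, because each $Q$ has only one neighbor in $R$. So this cycle bounds a face in a drawing of $G'-z$, and placing $z$ there gives a plane drawing of $G'$. In this drawing the neighbors of $b_Q$ have the cyclic order $z,a_1,a_2,a_3$.

As $G$ is not planar, for some $Q\in{\cal Q}$ the graph formed by the edges with an end in $Q$ cannot be drawn in a disc with $z,a_1,a_2,a_3$ on the boundary in this order. Fix this $Q$. By Lemma~\ref{2path} and quasi-4-connectivity, there are disjoint paths $P$ from $a_1$ to $a_3$ and $P'$ from $z$ to $a_2$, with all internal vertices in $Q$.

\medskip
To prove (8.1), suppose $z$ is a hub. Then $N(z)=V(C)-\{h\}$. We have $\{a_1,a_3\}\ne\{v_1,v_5\}$, since otherwise $Q\cup\{z\}$ has only three neighbors, and these separate it from $\{h,v_3\}$. So by symmetry we may assume $v_1\notin N(Q)$. Shorten $P'$ so that it contains just one neighbor $y$ of $z$. Some subpath of $P$ is internally disjoint from $C$ and has its ends in different components of $C-\{h,y\}$. Extend $P'-z$ from $a_2$, through the connected graph $R-Q$, to $v_2$ and then to $v_1$. These two paths form a cross on $C$ with all ends in $N(z)$. Its set of ends is good, a contradiction.

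\medskip
Now suppose (8.2) fails. Let $I=\{h,p\}$ and $E=V(C_I)-N(I)$. Then $|E|\le 2$ and all vertices of $E$ are inner.

We claim that $C_I$ avoids every $Q'\in{\cal Q}$. The only inner vertex of $N(Q')$ is $z$, so $Q'$ avoids $N(I)$. Suppose $Q'$ contains a vertex of $E$, lying on a face $g$ at $p$. Then $Q'$ contains all vertices of $E$ on $g$, and both neighbors of $p$ on $g$ are in $N(Q')\cap X$. They are not both on $C$, since $C$ is induced and contains the edge $ph$. So one of them is $z$ and the other is outer. Then $g$ is the other face on $pz$ and is open for $z$, contrary to our assumption. This proves the claim.

The graph $G-(Q\cup I\cup E\cup\{z\})$ has three disjoint paths from $N(I)-\{z\}$ to $\{a_1,a_2,a_3\}$. For otherwise, by Menger's theorem, $E\cup\{z\}$ and at most two further vertices separate $I$ from $Q$, contrary to (3). We may assume each path meets $C_I$ only in its first vertex. No member of ${\cal Q}$ is met by two of the paths. So they give, with the edges at $b_Q$, a fan in $G'$ from $b_Q$ to four vertices of $C_I$, one of which is $z$. By the planarity of $G'$, the order of these vertices on $C_I$ agrees with the order $z,a_1,a_2,a_3$.

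Hence the three paths extend $P,P'$ to a cross on $C_I$ with all ends in $N(I)$. By (5), we may assume that one end is $v_2$, which is adjacent to both $h$ and $p$. Some $w\in I$ is then adjacent to three of the ends. So the set of ends is good, using $w$ and the cycle $C_I$. This contradiction proves (8).

\medskip
We finish by discharging. Euler's formula for $G[X]$ gives
$$\sum_{v\ \mathrm{inner}}(6-d_G(v))+\sum_{v\in V(D)}(4-d_{G[X]}(v))=6+\sum_f2(|f|-3).$$
As $\lambda(X)\le 5$, the number of inner vertices of degree 5 exceeds $\sum_f2(|f|-3)$. Each such vertex $v$ distributes one unit of charge among its large faces, which exist by (6), as follows.
\begin{itemize}
\item [(D1)] Suppose no face is open for $v$. If $\epsilon(v)\le 3$, the large faces at $v$ get equal shares. If $\epsilon(v)\ge 4$, each face $f$ at $v$ gets $(|f|-3)/\epsilon(v)$.
\item [(D2)] Suppose $\epsilon(v)\ge 4$, exactly one face $g$ is open for $v$, and $g$ is tight. Then $g$ gets $1/2$. A face of length 4 that shares with $g$ an edge at $v$ gets nothing. The other faces $f$ at $v$ share $1/2$ in proportion to $|f|-3$.
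\item [(D3)] In all other cases, the faces open for $v$ get equal shares.
\end{itemize}
In (D2), one neighbor of $v$ on $g$ is a hub, so at most one large face is left out. Hence each face $f\ne g$ gets at most $(|f|-3)/4$. It follows that
\begin{itemize}
\item [(9)] if $v$ sends more than $1/2$ to a face $f$ with $|f|\le 5$, then $v$ is a hub or $f$ is open for $v$.
\end{itemize}
We obtain a contradiction by showing that every large face $f$ gets at most $2(|f|-3)$. This is clear if $|f|\ge 6$. If $|f|=5$ and $f$ gets more than 4, then all its vertices are inner, and by (9) four of them are hubs, contrary to (7). If $|f|=4$ and $f$ is not tight, then by (9) each pair of opposite vertices sends at most 1.

So let $f=hpzp'$, where $h$ is a hub and $z$ is inner. By (8.1) and (9), $z$ sends at most $1/2$ to $f$. By (8.2) and its counterpart for $p'$, neither $p$ nor $p'$ is a hub. So by (9), $p$ and $p'$ together send at most 1. If the other face on $pz$ or on $p'z$ is open for $z$, then $z$ sends nothing to $f$, by (D2) or (D3); so $f$ gets at most 2.

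Suppose neither of these faces is open for $z$. By (8.2), if $p$ is inner then $\epsilon(p)\ge 4$ or some face other than $f$ is open for $p$. So the rules show that $p$ sends to $f$ at most $1/4$ if $p'$ is inner, and at most $1/2$ if $p'$ is outer. The same holds with $p$ and $p'$ exchanged. Thus $p$ and $p'$ together send at most $1/2$, and again $f$ gets at most 2. \qed

\section{Finding $TK_5$}

\noindent{\it Proof of Theorem~\ref{set}.} The set $V(G)-F$ is a region with at least five vertices, and $\lambda(V(G)-F)=0$. No vertex is low for $F$, so $F$ is rich. The theorem follows from Lemmas~\ref{process} and \ref{cap}. \qed

\medskip
\noindent{\it Proof of Theorem~\ref{main}.} By passing to a component, it suffices to prove the following statement. We use induction on $|V(G)|$.
\begin{quote}
Let $G$ be connected with $|V(G)|\ge 3$, let $xv\in E(G)$, and suppose all vertices other than $x,v$ have degree at least 5. Then $G$ contains a $TK_5$ in which $x$ is not a branch vertex, or has a planar end avoiding $x$ and $v$.
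\end{quote}
Since $xv\in E(G)$, for every cut $S$ some component of $G-S$ avoids $x$ and $v$. We may assume that
\begin{itemize}
\item [(1)] $G$ is 3-connected.
\end{itemize}
For otherwise, let $S$ be a minimum cut and let $A$ be the vertex set of a component of $G-S$ avoiding $x,v$. Choose $x'\in S$, with $x'=x$ if $x\in S$. Let $v'$ be the other vertex of $S$ if $|S|=2$, and any neighbor of $x'$ in $A$ if $|S|=1$. Apply induction to $G':=G[A\cup S]+x'v'$. A planar end of $G'$ avoiding $x',v'$ is a planar end of $G$ avoiding $x,v$. A $TK_5$ in $G'$ gives one in $G$ with the same branch vertices, because an added edge $x'v'$ can be replaced by a path through another component of $G-S$.

\medskip
We may also assume that
\begin{itemize}
\item [(2)] $G$ has a 3-cut.
\end{itemize}
For suppose $G$ is 4-connected. If $G$ is planar then $V(G)-\{x,v\}$ is a planar end. Otherwise let $F=\{x\}$. Then $V(G)-F$ is a region, only $v$ can be low for $F$, and $\lambda(V(G)-F)\le 1$. So Lemmas~\ref{process} and \ref{cap} give the $TK_5$.

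\medskip
Choose a 3-cut $S$ and a component of $G-S$ avoiding $x,v$, so that its vertex set $A$ is minimal. Then $|A|\ge 2$, and
\begin{itemize}
\item [(3)] every nonempty proper subset of $A$ has at least four neighbors. In particular, each vertex of $S$ has at least two neighbors in $A$.
\end{itemize}
Write $S=\{s,s_1,s_2\}$, with $s=x$ if $x\in S$, and $s=v$ if $v\in S$ and $x\notin S$. Let $X=A\cup\{s_1,s_2\}$ and $F=V(G)-X$. Every component of $G-S$ is adjacent to all of $S$, so $F$ is connected and $X$ is a region. Moreover, $x\in F$, only $s_1$ and $s_2$ can be low for $F$, and $\lambda(X)\le 4$.

\begin{itemize}
\item [(4)] $F$ is rich.
\end{itemize}
Condition (R2) is vacuous. In (R1) we may assume that $t_1=s_1$ and $t_2=s_2$; so $t_3$ is a neighbor of $s$ in $A$. If $c=s$, take any component of $G-S$ other than $G[A]$. So let $c\ne s$. The vertex $s_1$ has two neighbors in $F$. This is clear if $s_1\ne v$, as $s_1$ is low. If $s_1=v$, then $s_1$ is adjacent to $s=x$ and to $F-\{s\}$. Hence some component of $G[F]-c$ is adjacent to $s_1$. By (1), it has a neighbor outside $\{c,s_1\}$. So it contains $s$ or is adjacent to $s_2$. This proves (4).

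\medskip
By Lemma~\ref{process}, we may assume that $X$ contains a cap $Y$. Obtain $G_1$ from $G$ by identifying all vertices outside $A\cup S$ to a vertex $o$, whose neighborhood is then $S$. Note that $Y$ is a cap in $G_1$.

\begin{itemize}
\item [(5)] $G_1$ is quasi-4-connected.
\end{itemize}
Let $U,T,W$ be a partition of $V(G_1)$ with $|T|\le 3$, $U$ and $W$ nonempty, and no edge between $U$ and $W$. If $o\notin T$, say $o\in W$, then $U\subseteq A$; so by (3), $U=A$, $T=S$ and $W=\{o\}$. Now let $o\in T$. We may assume $|U\cap S|\le 1$. Then $U\cap A$ has at most three neighbors. It is not all of $A$, since each vertex of $W$ lies in $A$ or is adjacent to $A$. So by (3), $U$ consists of one vertex of $S$, and $|T|=3$. This proves (5).

\medskip
If $G_1$ is planar, then $A$ is a planar end of $G$. Otherwise, by Lemma~\ref{cap}, $G_1$ contains a $TK_5$ with all branch vertices in $Y$. If it passes through $o$, we reroute it through a component of $G-S$ other than $G[A]$. This gives a $TK_5$ in $G$ in which $x$ is not a branch vertex. \qed

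\medskip
\noindent{\it Proof of Corollary~\ref{mader}.} Suppose $G$ has minimum degree at least 5 and no $TK_5$. By Theorem~\ref{main}, $G$ has a planar end. Let $A$ be a minimal one and let $k=|N(A)|$. Then $A$ is connected. Each vertex of $N(A)$ has at least two neighbors in $A$, since otherwise removing its neighbor from $A$ leaves a planar end. So $G[A\cup N(A)]$ is a connected planar graph with $n=|A|+k\ge 6$ vertices and at least $5|A|/2+k>12(n-2)/5$ edges. By Euler's formula, some edge lies on two triangular faces. These form a $K_4^-$. \qed

\medskip
\noindent{\it Proof of Corollary~\ref{choose}.} Let $G$ be a smallest graph with no $TK_5$ that cannot be colored from some lists of size 5. Then $G$ has minimum degree at least 5. By Theorem~\ref{main}, it has a planar end $A$, which we may take to be connected. Color $G-A$, and delete from the list of each vertex of $A$ the colors of its neighbors in $N(A)$. The graph $G[A]$ has a plane drawing with all neighbors of $N(A)$ on the outer face. At most one vertex of $A$ has three neighbors in $N(A)$, since $K_{3,3}$ is not planar. So the coloring extends to $A$ by Lemma~\ref{list}, a contradiction. \qed

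\end{document}
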